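\documentclass{article}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{mydef}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\newtheorem{cond}{Assumption}

\def\bx{\boldsymbol{x}}
\def\by{\boldsymbol{y}}
\def\bu{\boldsymbol{u}}
\def\bv{\boldsymbol{v}}
\def\bU{\boldsymbol{U}}
\def\dv{\mathrm{div}}
\def\dt{\frac{d}{dt}}
\def\pt{\partial_t}
\def\pr{\partial_r}
\def\MBE{M_{BE}}
\def\One{\mathbf{1}}

\title{Finite Time Collapse of Spherically Symmetric Isothermal Navier-Stokes-Poisson Flows above the Bonnor-Ebert Mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A self-gravitating isothermal cloud under a constant external pressure has a spherical equilibrium exactly when its mass does not exceed the Bonnor-Ebert mass $\MBE$. We prove the dynamical form of this criterion for the spherically symmetric free boundary Navier-Stokes-Poisson equations with any constant kinematic viscosity. If $M>\MBE$, then every classical solution collapses in finite time, whatever its initial profile, velocity and energy. The threshold is sharp. For arbitrary mass, every solution either collapses in finite time or converges to one hydrostatic equilibrium. When $M>\MBE$ and the flow is continued by a vanishing rigid core, a point mass appears in finite time and it absorbs the whole cloud as $t\to\infty$.
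\end{abstract}

\tableofcontents

\section{Introduction}
A viscous isothermal gas cloud moving under its own gravity in a domain $\Omega_t\subset\mathbb{R}^3$ obeys
\begin{equation}\label{nsp}
\begin{cases}
\pt\rho+\dv(\rho\bu)=0,\\
\pt(\rho\bu)+\dv(\rho\bu\otimes\bu)+\nabla\rho=\nu\,\dv(\rho D\bu)-\rho\nabla\varPhi,\\
\Delta\varPhi=4\pi\rho\One_{\Omega_t}.
\end{cases}
\end{equation}
Here $\rho$ is the density, $\bu$ the velocity, $D\bu=\frac12(\nabla\bu+\nabla\bu^T)$, and $\varPhi$ the Newtonian potential. The sound speed and the gravitational constant are set to $1$. The kinematic viscosity $\nu>0$ is constant, so the viscous stress is proportional to the density, as in \cite{BD,CHWY,CZZ,DL}. The boundary moves with the gas, and the ambient medium exerts a constant pressure $P>0$ on it:
\begin{equation}\label{bc}
(\rho I-\nu\rho D\bu)\boldsymbol{n}=P\boldsymbol{n}\quad\text{on }\partial\Omega_t,
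\end{equation}
where $\boldsymbol{n}$ is the outer unit normal.

The regular spherical steady states are the Bonnor-Ebert spheres. Let $\theta$ solve Emden's equation
\begin{equation}\label{emden}
\theta''+\frac2s\theta'=e^{-\theta},\qquad\theta(0)=\theta'(0)=0.
\end{equation}
The sphere of central density $\rho_c>P$ is $\rho=\rho_ce^{-\theta(s)}$, $s=\sqrt{4\pi\rho_c}\,|\bx|$, truncated where $\rho=P$. The largest mass in this family is
\begin{equation}\label{MBE}
\MBE=\frac1{\sqrt{4\pi P}}\max_{s>0}s^2\theta'(s)e^{-\theta(s)/2}\approx1.18\,P^{-\frac12}.
\end{equation}

Ebert \cite{Ebert} and Bonnor \cite{Bonnor} found this bound, and their conclusion that a heavier cloud must collapse is a basic criterion of star formation. It is supported by virial considerations \cite{McCrea} and by computations \cite{Hunter,FC}. The absence of equilibria, however, does not by itself say what the flow does. It leaves open oscillation, slow contraction for all time, and a singularity unrelated to gravity. The usual virial identity does not decide the matter, because its kinetic term has the unfavorable sign.

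The rigorous collapse results for gases with inertia that we know concern special solutions and their perturbations. For the Euler-Poisson equations, Guo, Had\v{z}i\'c and Jang constructed collapsing stars close to dust \cite{GHJ1} and the isothermal Larson-Penston solution \cite{GHJ2}. With Schrecker they proved the radial stability of the latter \cite{GHJS}. For viscous polytropes, Jang and Tice \cite{JT} proved the instability of Lane-Emden stars when $\frac65<\gamma<\frac43$, and Luo, Xin and Zeng \cite{LXZ} proved their stability when $\frac43<\gamma<2$. Ducomet and Zlotnik \cite{DZ} studied the convergence to equilibrium of large solutions outside a fixed hard core, which rules out concentration at the center. Blow-up for all radial data of large mass is known for the Smoluchowski-Poisson equation in a ball \cite{BHN}; see also \cite{CRS}. That model has no inertia and reduces to a scalar parabolic equation.

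In this paper we prove the Bonnor-Ebert criterion for spherically symmetric solutions of (\ref{nsp})-(\ref{bc}), with the exact constant (\ref{MBE}), for data of any size and for every $\nu>0$. To our knowledge it had not been proved for any model with inertia.

\section{Formulation and main results}
Let $r=|\bx|$, $\rho=\rho(r,t)$ and $\bu=u(r,t)\bx/r$. The main case is the ball $\Omega_t=\{r<R(t)\}$. To follow the gas beyond its first singularity, we also allow a massless rigid core of radius $\xi\in(0,1]$. Then $\Omega_t=\{\xi<r<R(t)\}$ and $u(\xi,t)=0$. This is the approximation from which radial weak solutions are constructed in \cite{Hoff,CHWY,Cao}. The ball is referred to as the case $\xi=0$.

Put
\begin{equation*}
n=4\pi r^2\rho,\qquad m(r,t)=\int_\xi^rn(s,t)\,ds,\qquad\Pi=4\pi P.
\end{equation*}
The total mass is $M$, and we set $m=M$ for $r\ge R(t)$. In the mass coordinate $x=m(r,t)\in[0,M]$ we have $r_t=u$, $r_x=1/n$ and $n_t=-n^2u_x$. The momentum equation reads
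\begin{equation}\label{lag}
u_t=(\nu n^2u_x-n)_x+\frac2r-\frac{2\nu u+x}{r^2},
\end{equation}
with the boundary conditions
\begin{equation}\label{lagbc}
r=\xi,\quad u=0\quad\text{at }x=0,\qquad n-\nu n^2u_x=\Pi R^2\quad\text{at }x=M.
\end{equation}
Subscripts denote derivatives in $(x,t)$, while $\pt$ and $\pr$ denote derivatives in $(r,t)$. In particular $\pr u=nu_x$.

\begin{mydef}[classical solutions]\label{defsol}
A spherically symmetric solution on $[0,T)$ is classical if its flow map $\eta(\cdot,t):\overline{\Omega_0}\to\overline{\Omega_t}$ is a diffeomorphism and $\bu\circ\eta\in C^{2+\beta,1+\beta/2}(\overline{\Omega_0}\times[0,T'])$ for all $T'<T$. We fix $\beta=\frac12$.
\end{mydef}

\begin{cond}\label{data}
The data $\rho_0\in C^2(\overline{\Omega_0})$ and $\bu_0\in C^3(\overline{\Omega_0})$ are spherically symmetric, the mass is $M$, and
\begin{equation}\label{C0}
C_0^{-1}\le\rho_0\le C_0,\qquad|u_0|+|\pr\rho_0|\le C_0r.
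\end{equation}
At $r=R(0)$ we have $\rho_0(1-\nu\pr u_0)=P$. If $\xi>0$, then $u_0=\pr\rho_0=0$ near $r=\xi$.
\end{cond}

On a ball, all radial data of this regularity with positive density satisfy (\ref{C0}) for some $C_0$. So Assumption \ref{data} restricts only smoothness and compatibility. By Lemma \ref{local}, such data launch a unique classical solution on a maximal interval $[0,T_*)$. Unless further dependence is indicated, constants depend only on $M,P,\nu,C_0$, and in particular not on $\xi$.

We measure gravitational concentration by the \emph{Jeans number}
\begin{equation}
J(t)=\max_r\frac{m(r,t)}r=\max_{0<x\le M}\frac{x}{r(x,t)},
\end{equation}
which is continuous on $[0,T_*)$. It is the largest ratio of gravitational to thermal energy per unit mass. Since $J^3\le\frac{4\pi}3M^2\|\rho\|_{L^\infty}$, blow-up of $J$ implies blow-up of the density.

\begin{mydef}[equilibria]\label{defeq}
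An equilibrium of mass $M$ consists of $R>0$ and a positive function $n\in C^1((0,R])$ such that $m(r)=\int_0^rn\,ds$ satisfies $\sup m/r<\infty$ and
\begin{equation}\label{static}
n'=\Big(\frac2r-\frac m{r^2}\Big)n,\qquad n(R)=\Pi R^2,\qquad m(R)=M.
\end{equation}
\end{mydef}

The first theorem describes all solutions of arbitrary mass.

\begin{theorem}[Collapse or convergence]\label{Thm1}
Let $\xi=0$ and let Assumption \ref{data} hold. Exactly one of the following occurs.

I. (Collapse) $T_*<\infty$, and
\begin{equation}\label{blowup}
\limsup_{t\nearrow T_*}J(t)=\infty,\qquad J(t)\le C+\frac C{T_*-t}.
\end{equation}

II. (Convergence) $T_*=\infty$, $J$ is bounded, and $m(\cdot,t)$ converges uniformly as $t\to\infty$ to the mass function of an equilibrium of mass $M$.
\end{theorem}

The second theorem identifies the critical mass.

\begin{theorem}[Bonnor-Ebert criterion]\label{Thm2}
Let $\xi=0$. If $M>\MBE$, then every solution with data satisfying Assumption \ref{data} collapses in the sense of (\ref{blowup}), and $T_*\le T(M,P,\nu,C_0)<\infty$. If $0<M\le\MBE$, there is a smooth static solution of mass $M$.
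\end{theorem}

The proofs distinguish between bounded and large Jeans numbers. While $J$ is bounded, an explicit formula for the Bresch-Desjardins velocity \cite{BD} and a barrier show that no singularity forms. Dissipation then drives the flow towards an equilibrium. For large $J$ we use the variable
\begin{equation*}
w=\frac r\nu-u.
\end{equation*}
The isothermal pressure equals the viscous stress of the dilation $\bx/\nu$, so $w$ solves a parabolic equation with no pressure term. Absorbing the pressure into the velocity is in the spirit of the effective velocity of \cite{Haspot}. We add a weighted energy of a De Giorgi truncation of $w$ to a localized moment of the mass. The sum defines an invariant set, as in the potential well method \cite{PS}, and inside that set the gas keeps falling.

A singularity at time $T_*$ need not carry any mass. The third theorem shows what happens afterwards.

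\begin{theorem}[Formation of a point mass]\label{Thm3}
Let $M>\MBE$ and $0<\xi_j\to0$. Consider data with cores of radius $\xi_j$ which satisfy Assumption \ref{data} with a common $C_0$. The corresponding solutions are global. For every $\kappa>0$ there is $T_\kappa=T_\kappa(M,P,\nu,C_0)<\infty$ such that their mass functions satisfy
\begin{equation}\label{atom}
\liminf_{j\to\infty}m^j(s,t)\ge M-\kappa\qquad\text{for all }s>0\text{ and }t\ge T_\kappa.
\end{equation}
Thus every weak limit of $\rho^j(\cdot,t)$, $t\ge T_\kappa$, has an atom of mass at least $M-\kappa$ at the origin.
\end{theorem}

\begin{rmk}
Any data on a ball can be approximated as in Theorem \ref{Thm3}. Multiply $u_0$ and $\rho_0-\rho_0(0)$ by $\chi(r/\xi)$, where $\chi$ is smooth, $\chi=0$ on $[0,2]$ and $\chi=1$ on $[3,\infty)$. Then restore the mass with a small multiple of a fixed interior bump function.
\end{rmk}

\begin{rmk}
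Spherical symmetry and the form of the viscous stress are both used in the proofs. For constant dynamic viscosities we obtain only the weaker statement in Remark \ref{constvisc}. We make no claim about the inviscid equations.
\end{rmk}

Section \ref{secstatic} classifies the equilibria. Section \ref{secbounded} treats solutions with bounded Jeans number. In Section \ref{seccollapse} we construct the invariant set and prove the three theorems. Local existence and continuation are in Appendix \ref{applocal}.

\section{Hydrostatic equilibria}\label{secstatic}
The phase plane analysis in this section is classical \cite{Chan,JL}. We include it because Definition \ref{defeq} allows a singular center.

\begin{lem}\label{equilibria}
Equilibria of mass $M$ exist if and only if $0<M\le\MBE$. For each such $M$ there are at most countably many, and at least one is a smooth Bonnor-Ebert sphere.
\end{lem}
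\begin{proof}
With $\mu=m/r$ and $\tau=\log r$, (\ref{static}) becomes
\begin{equation}\label{plane}
\dot\mu=n-\mu,\qquad\dot n=(2-\mu)n.
\end{equation}
The function $H=\frac12(\mu-2)^2+n-2\log n$ is proper on $\{n>0\}$ and has its minimum at $(2,2)$. It satisfies $\dot H=-(\mu-2)^2$, and the only invariant subset of $\{\mu=2\}$ is the point $(2,2)$.

Consider an equilibrium as $\tau\to-\infty$. If $H$ stays bounded, the orbit tends to $(2,2)$ by LaSalle's principle. Since $H$ is nonincreasing, the orbit is then constant. This is the singular isothermal sphere $\rho=1/(2\pi r^2)$.

Otherwise $H\to\infty$. As $\mu$ is bounded, either $n\to0$ or $n\to\infty$. The formula $\mu(\tau)=\int_{-\infty}^\tau e^{s-\tau}n(s)\,ds$ excludes the second case and gives $\mu\to0$ in the first. The origin is a saddle of (\ref{plane}) with eigenvalues $-1$ and $2$, so exactly one orbit $\Gamma\subset\{n>0\}$ leaves it. It is given by $(\mu,n)=(s\theta',s^2e^{-\theta})$, with $\theta$ as in (\ref{emden}).

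The conditions at $r=R$ say that $R=\sqrt{n/\Pi}$ and $M\sqrt\Pi=\mu\sqrt n$. Hence the equilibria of mass $M$ correspond to the points of $\Gamma\cup\{(2,2)\}$ where $\mu\sqrt n=M\sqrt\Pi$. As $\tau\to+\infty$, $\Gamma$ tends to $(2,2)$, which is a focus with eigenvalues $(-1\pm i\sqrt7)/2$. So $\Gamma$ visits $\{\mu>2,\ n>2\}$, and $\mu\sqrt n$ attains on $\Gamma$ a maximum larger than $2\sqrt2$. Its range is therefore $(0,\MBE\sqrt\Pi]$. Finally, $\mu\sqrt n$ is analytic and nonconstant along $\Gamma$, so its level sets are countable.
\end{proof}

\section{Solutions with bounded Jeans number}\label{secbounded}
\subsection{A priori estimates}
Throughout this subsection we consider a classical solution with $0\le\xi\le1$ whose data satisfy Assumption \ref{data}. When $\xi=0$, no boundary terms arise at $x=0$, because $n$ vanishes there while $\pr u$ and $u/r$ are bounded.

\subsubsection{Free energy estimate}
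\begin{lem}\label{energy}
Let
\begin{equation*}
F=\int_0^M\Big(\frac{u^2}2+\log\rho-\frac xr\Big)dx+\frac\Pi3R^3,\qquad
\mathcal{D}=\nu\int_0^M\Big((\pr u)^2+\frac{2u^2}{r^2}\Big)dx.
\end{equation*}
Then $F'=-\mathcal{D}$. If $J\le\bar J$ on $[0,T]$, then, with a constant independent of $T$,
\begin{equation}\label{enbound}
\sup_{[0,T]}R+\int_0^T\mathcal{D}\,dt\le C(\bar J).
\end{equation}
\end{lem}
\begin{proof}
Multiply (\ref{lag}) by $u$, integrate by parts, and use (\ref{lagbc}) and $(\log\rho)_t=-nu_x-2u/r$. This gives $F'=-\mathcal{D}$. Since $\int_0^M\rho^{-1}dx\le\frac{4\pi}3R^3$, Jensen's inequality yields
\begin{equation*}
F\ge M\log\frac{3M}{4\pi R^3}-M\bar J+\frac\Pi3R^3\ge\frac\Pi6R^3-C(\bar J).
\end{equation*}
As $F(0)\le C$, (\ref{enbound}) follows.
\end{proof}

\subsubsection{Estimates in Lagrangian coordinates}
Define
\begin{equation*}
w=\frac r\nu-u,\qquad\delta=\pr\log\rho=n_x-\frac2r,\qquad v=u+\nu\delta,\qquad N(t)=n|_{x=M}.
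\end{equation*}
We have $\nu n^2w_x=n-\nu n^2u_x$, so (\ref{lag})-(\ref{lagbc}) give
\begin{equation}\label{weq}
\begin{gathered}
w_t=\nu(n^2w_x)_x-\Big(\frac1\nu+\frac{2\nu}{r^2}\Big)w+\frac r{\nu^2}+\frac x{r^2},\\
w|_{x=0}=\frac\xi\nu,\qquad\nu n^2w_x|_{x=M}=\Pi R^2.
\end{gathered}
\end{equation}
Since $n_t=-n^2u_x$, (\ref{lag}) can also be written as $v_t=-\delta-x/r^2$. Hence $y=v-r/\nu$ solves $y_t+y/\nu=-r/\nu^2-x/r^2$, that is,
\begin{equation}\label{vformula}
v=\frac r\nu+e^{-t/\nu}\Big(v_0-\frac{r_0}\nu\Big)-\int_0^te^{-(t-s)/\nu}\Big(\frac r{\nu^2}+\frac x{r^2}\Big)(x,s)\,ds.
\end{equation}
Here $r_0$ and $v_0$ are the initial values. By (\ref{C0}),
\begin{equation}\label{initial}
|w(x,0)|+|v_0|+r_0\le Cr_0\le C(x+\xi^3)^{\frac13}.
\end{equation}
The condition at $x=M$ reads $\nu N'+N=\Pi R^2$, so
\begin{equation}\label{Nformula}
N(t)=e^{-t/\nu}N(0)+\frac\Pi\nu\int_0^te^{-(t-s)/\nu}R(s)^2ds.
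\end{equation}

The next lemma is the weighted truncation estimate for (\ref{weq}).

\begin{lem}\label{truncation}
Let $k\in\mathbb{R}$ and $f=(k-w)_+$. Let $\phi=\phi(r)$ be Lipschitz and piecewise $C^1$, with $\phi f=0$ at $x=0$. Then
\begin{equation}\label{trunc}
\frac12\dt\int_0^M\phi^2f^2dx\le\int_0^M\Big\{(\nu\phi'^2+\phi\phi'u)f^2+\frac{\phi^2}{r^2}f\Big[\Big(2\nu+\frac{r^2}\nu\Big)(k-f)-\frac{r^3}{\nu^2}-x\Big]\Big\}dx.
\end{equation}
\end{lem}
\begin{proof}
The left side equals $\int\phi\phi'uf^2dx-\int\phi^2fw_t\,dx$. Insert (\ref{weq}) and note that $w=k-f$ where $f>0$. Since $(\phi(r))_x=\phi'/n$, the second order term contributes
\begin{equation*}
-\Pi R^2\phi^2f\big|_{x=M}-\nu\int_0^M\big(\phi^2n^2f_x^2+2\phi\phi'fnf_x\big)dx\le\nu\int_0^M\phi'^2f^2dx.\qedhere
\end{equation*}
\end{proof}

It gives one-sided bounds that do not involve the Jeans number.

\begin{lem}\label{onesided}
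There are constants $C_1$ and $K$ such that, on $[0,T_*)$,
\begin{equation}\label{upper}
u\le\frac r\nu+C_1,\qquad v\le\frac r\nu+C_1,\qquad r\le Ke^{2t/\nu}(x+\xi^3)^{\frac13}.
\end{equation}
\end{lem}
\begin{proof}
Let $C_1$ bound $|w(\cdot,0)|$ and $|v_0-r_0/\nu|$. The bound for $v$ follows from (\ref{vformula}). Next take $k=-C_1$ and $\phi=1$ in (\ref{trunc}). The right side is nonpositive and $f=0$ initially, so $w\ge-C_1$. This is the bound for $u$, and it implies $R\le Ce^{t/\nu}$.

For $\sigma>0$ let $\bar r=Ke^{2t/\nu}(x+\xi^3+\sigma)^{1/3}$. If $K$ is large, then $r<\bar r$ at $t=0$, at $x=0$ and at $x=M$. At a first point of contact we would have $r_t\ge\bar r_t=2r/\nu$ and
\begin{equation*}
\delta=-\frac{r_{xx}}{r_x^2}-\frac2r\ge-\frac{\bar r_{xx}}{\bar r_x^2}-\frac2{\bar r}=0.
\end{equation*}
Then (\ref{vformula}) and (\ref{initial}) give $r_t=v-\nu\delta\le r/\nu+Cr/K$, which is impossible for $K>C\nu$. Let $\sigma\to0$.
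\end{proof}

\subsubsection{Estimate in Eulerian coordinates}
A bound on $J$ only gives $m\le Jr$. The following lemma improves this to a bound on the mean density.

\begin{lem}\label{meandensity}
If $J\le\bar J$ on $[0,T]$, then $m(r,t)\le C(\bar J)e^{C(\bar J)t}r^3$ on $[0,T]$.
\end{lem}
\begin{proof}
The mass function solves
\begin{equation}\label{meq}
\pt m=-u\,\pr m=(\nu\delta-v)\pr m,\qquad\delta=\frac{\pr^2m}{\pr m}-\frac2r.
\end{equation}
We compare it with
\begin{equation*}
\bar m=\frac{2\bar Jr^3}{r^2+a^2},\qquad a(t)=a_0e^{-\lambda t},\qquad\lambda=\frac{12\bar J+2}\nu,
\end{equation*}
where $a_0<\min\{1,M/\bar J\}$ will be small. For $r\ge a$ we have $\bar m\ge\bar Jr\ge m$. For $r\le a$ we have $\bar m\ge\bar Jr^3/a^2$. So $m\le\bar m$ at $t=0$ if $a_0$ is small. The ratio $m/\bar m$ is continuous up to the center. It is therefore enough to show that $m\le2\bar m$ on an interval $[0,t_1]$ implies $m\le\bar m$ there.

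If $m\le2\bar m$, then $x\le4\bar Jr(x,s)^3/a(s)^2$ for all $s\le t_1$. Using this at the times $s$ and $t$, we obtain
\begin{equation*}
\int_0^t\frac{x\,ds}{r(x,s)^2}\le x^{\frac13}(4\bar J)^{\frac23}\int_0^ta(s)^{-\frac43}ds\le\frac{3\bar J}\lambda\frac{r(x,t)}{a(t)^2}\le\frac{\nu r}{4a^2}.
\end{equation*}
By (\ref{initial}) and (\ref{upper}), the other terms of (\ref{vformula}) that can be negative have size at most
\begin{equation*}
Ce^{2t/\nu}(x^{\frac13}+\xi)\le C(\bar J)e^{2t/\nu}a^{-\frac23}r\le C(\bar J)a_0^{\frac43}\frac r{a^2}.
\end{equation*}
Hence $v\ge-\nu r/(2a^2)$ if $a_0$ is small, depending on $\bar J$.

Suppose that $m-\bar m$ reaches a value $\sigma>0$ for the first time. At that point $\xi<r<a<M/\bar J\le R$, so it is an interior point. There $\pt m\ge\pt\bar m\ge0$, $\pr m=\pr\bar m>0$ and
\begin{equation*}
\delta\le\frac{\pr^2\bar m}{\pr\bar m}-\frac2r=\frac{2r}{r^2+3a^2}-\frac{4r}{r^2+a^2}\le-\frac r{a^2}.
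\end{equation*}
Now (\ref{meq}) gives $\pt m<0$, a contradiction. Thus $m\le\bar m\le2\bar Jr^3/a^2$.
\end{proof}

Together with Lemma \ref{continuation}, this shows that only gravitational concentration can end a classical solution.

\begin{cor}\label{criterion}
If $T_*<\infty$, then $J$ is unbounded on $[0,T_*)$. In particular $T_*=\infty$ when $\xi>0$, since then $J\le M/\xi$.
\end{cor}

\subsection{Compactness arguments}
The pressure is linear in the density, so weak convergence suffices to identify the limit of a slowly moving flow.

\begin{lem}\label{compact}
Let $(r^j,u^j)$ be classical solutions with $0\le\xi_j\to0$ whose data satisfy Assumption \ref{data}. Suppose that $J^j\le\bar J$ on $[0,t_j+1]$ and $\int_{t_j}^{t_j+1}\mathcal{D}^jdt\to0$. Then a subsequence of $r^j(\cdot,t_j)$ converges in $L^2(0,M)$ to the inverse of the mass function of an equilibrium of mass $M$.
\end{lem}
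\begin{proof}
Translate $[t_j,t_j+1]$ to $[0,1]$. By Lemma \ref{energy}, $x/\bar J\le r^j\le R^j\le C$. Hence
\begin{equation}\label{small}
\int_0^1\int_0^M\big((u^j)^2+(\pr u^j)^2\big)dx\,dt\to0.
\end{equation}
By Helly's theorem, a subsequence of $r^j(\cdot,0)$ converges in $L^2$ to a nondecreasing function $r_\infty\ge x/\bar J$. By (\ref{small}), $r^j(\cdot,t)\to r_\infty$ in $L^2$, uniformly for $t\in[0,1]$. Put $R_\infty=r_\infty(M-)$. Since $R^j(t)$ exceeds the average of $r^j(\cdot,t)$ over any interval $[x,M]$, we have $\liminf_j\min_tR^j\ge R_\infty$.

Fix $0\le\vartheta\in C_c^\infty(0,1)$ with integral $1$. Along a further subsequence, the images of $\vartheta\,dt$ under $R^j$ converge to a probability measure $\omega$ on $[R_\infty,C]$. For $\phi\in C_c^\infty(0,\infty)$ and large $j$, (\ref{lag})-(\ref{lagbc}) give, with the index $j$ omitted,
\begin{equation}\label{virial}
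\dt\int_0^M\phi u\,dx=\int_0^M\Big[\phi'(u^2+1-\nu\pr u)+\phi\Big(\frac2r-\frac{2\nu u+x}{r^2}\Big)\Big]dx-\Pi R^2\phi(R).
\end{equation}
Integrating against $\vartheta$ and using (\ref{small}), we find
\begin{equation}\label{limit}
\int_0^M\Big[\phi'(r_\infty)+\phi(r_\infty)\Big(\frac2{r_\infty}-\frac x{r_\infty^2}\Big)\Big]dx=\Pi\int s^2\phi(s)\,d\omega(s).
\end{equation}

Let $n$ be the image of $dx$ under $r_\infty$. By (\ref{limit}), its distributional derivative is a locally finite measure on $(0,\infty)$. So $n$ is a function of locally bounded variation. In particular it has no atoms, and $m(r)=\int_0^rn\,ds$ satisfies $m(r_\infty(x))=x$ and $m\le\bar Jr$. Now (\ref{limit}) becomes
\begin{equation*}
n'=\Big(\frac2r-\frac m{r^2}\Big)n-\Pi r^2\omega\quad\text{on }(0,\infty).
\end{equation*}
Since $n=0$ for $r>R_\infty$, the measure $\omega$ is the Dirac mass at $R_\infty$. Therefore $n(R_\infty-)=\Pi R_\infty^2$, and (\ref{static}) holds. The equation for $n$ is linear once $m$ is given, so $n>0$.
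\end{proof}

\begin{cor}\label{reach}
Let $M>\MBE$. For every $\bar J$ there are $T_0<\infty$ and $\xi_0>0$ with the following property. Every solution with $0\le\xi\le\xi_0$ and data as in Assumption \ref{data} has $J(t)>\bar J$ at some time $t<\min\{T_0,T_*\}$.
\end{cor}
\begin{proof}
Otherwise, by Corollary \ref{criterion}, there are solutions with $\xi_j\le1/j$ that exist on $[0,j]$ and satisfy $J^j\le\bar J$ there. By (\ref{enbound}), the dissipation of the $j$-th solution on some unit interval is at most $C/j$. Lemma \ref{compact} gives an equilibrium of mass $M$, which contradicts Lemma \ref{equilibria}.
\end{proof}

\begin{rmk}\label{constvisc}
Lemmas \ref{energy} and \ref{compact} also hold on a ball for constant positive shear and bulk viscosities. In that case $\mathcal{D}\ge c\int|\nabla\bu|^2d\bx\ge c\sup_rru^2$. This bound shows that $r^{3/2}$ is asymptotically independent of time, and that the kinetic and viscous terms in the analogue of (\ref{virial}) vanish in the limit. For that model we conclude that no global classical solution with $M>\MBE$ has bounded Jeans number. We do not prove that its collapse takes finite time.
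\end{rmk}

\section{Collapse of the cloud}\label{seccollapse}
\subsection{An invariant set}
Let $C_1$ be as in Lemma \ref{onesided} and put $\varepsilon=\min\{\frac1{100\nu},\frac1M\}$. We work with a mass $x_0\in(0,M]$, a speed $k$ and a length $L$ such that
\begin{equation}\label{parameters}
k=\varepsilon x_0\le1,\qquad2\xi<L\le c_0x_0.
\end{equation}
The constant $c_0$ is fixed so small that (\ref{parameters}) implies
\begin{equation}\label{Lsmall}
L\le\frac{\nu k}2,\qquad\frac54L\Big(\frac L\nu+C_1\Big)\le\frac{3\nu}{16}.
\end{equation}
Define
\begin{equation*}
\psi(r)=\begin{cases}(r/L)^{\frac14},&r\le L,\\(L/r)^2,&r\ge L,\end{cases}
\qquad
\Psi(r)=\int_0^{\min\{r,L\}}\psi^2ds=\frac{2L}3\min\Big\{\frac rL,1\Big\}^{\frac32}.
\end{equation*}
Let $\phi=r\psi$ if $\xi=0$, and $\phi=r\psi\min\{1,r/\xi-1\}$ if $\xi>0$. With $f=(k-w)_+$ and $X\in[x_0,M]$, put
\begin{equation*}
\mathcal{L}_X=\frac12\int_0^M\phi^2f^2dx+\frac12\int_0^Xx\Psi(r)\,dx,\qquad
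\mathcal{G}_X=\int_0^Xx\psi^2\One_{\{r<L\}}dx.
\end{equation*}
By (\ref{upper}), $0\le f\le1+C_1$.

\begin{lem}\label{lyapunov}
At times when $r(x_0/2,t)<L$, we have
\begin{equation}\label{lyap}
\dt\mathcal{L}_X+\frac k8\mathcal{G}_X\le C_2\sqrt{\xi/L}.
\end{equation}
\end{lem}
\begin{proof}
We first bound the integrand $I$ on the right side of (\ref{trunc}). Note that $r^2k/\nu-r^3/\nu^2\le\nu k^3\le\nu k$ for all $r\ge0$.

For $2\xi<r<L$ we have $\phi'=\frac54\psi$. By (\ref{upper}) and (\ref{Lsmall}), the coefficient of $\psi^2f^2$ in $I$ is at most
\begin{equation*}
\frac{25\nu}{16}+\frac{3\nu}{16}-2\nu=-\frac\nu4.
\end{equation*}
For $r>L$ we have $\phi'=-\psi$, and $u\ge-k$ wherever $f>0$. The same coefficient is then at most
\begin{equation*}
\nu+rk-2\nu-\frac{r^2}\nu\le-\frac{3\nu}4.
\end{equation*}
In both regions it follows that
\begin{equation}\label{integrand}
I\le\psi^2\Big[-\frac\nu4f^2+(3\nu k-x)f\Big].
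\end{equation}
For $\xi<r<2\xi$ we have $0\le\phi\le r\psi$ and $0\le\phi'\le4\psi$, so $I\le C\psi^2$. The right side of (\ref{integrand}) is at least $-C\psi^2$. Hence (\ref{integrand}) holds in this region up to an error $C\sqrt{\xi/L}$.

For $r<L$, (\ref{Lsmall}) gives $u=r/\nu-w\le f-k/2$. Therefore
\begin{equation*}
\frac12\dt\int_0^Xx\Psi(r)\,dx\le\frac12\int_0^Mx\psi^2f\,dx-\frac k4\mathcal{G}_X.
\end{equation*}
Add this to (\ref{trunc}). Since
\begin{equation*}
-\frac\nu4f^2+\Big(3\nu k-\frac x2\Big)f\le9\nu k^2\One_{\{x<6\nu k\}},
\end{equation*}
we arrive at
\begin{equation}\label{almost}
\dt\mathcal{L}_X+\frac k4\mathcal{G}_X\le9\nu k^2\int_0^{6\nu k}\psi^2dx+C_2\sqrt{\xi/L}.
\end{equation}

It remains to absorb the contribution of the innermost particles. Because $r(x_0/2,t)<L$, the function $\psi(r(x,t))$ increases with $x$ on $[0,x_0/2]$. Let $\psi_*$ be its value at $x_0/4$. Then
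\begin{equation}\label{Glower}
\mathcal{G}_X\ge\psi_*^2\int_{x_0/4}^{x_0/2}x\,dx=\frac3{32}x_0^2\psi_*^2.
\end{equation}
Since $\nu k\le x_0/100$, the integral term in (\ref{almost}) is at most
\begin{equation*}
54\nu^2k^3\psi_*^2\le\frac3{256}kx_0^2\psi_*^2\le\frac k8\mathcal{G}_X.\qedhere
\end{equation*}
\end{proof}

The hypothesis of Lemma \ref{lyapunov} persists if $\mathcal{L}_{x_0}$ is small at one time.

\begin{cor}\label{invariant}
Let $t_0<t_1<T_*$, and suppose that
\begin{equation}\label{well}
\mathcal{L}_{x_0}(t_0)\le\frac{x_0^2L}{16},\qquad C_2\sqrt{\xi/L}\,(t_1-t_0)<\frac{x_0^2L}{16}.
\end{equation}
Then $r(x_0/2,t)<L$ for $t\in[t_0,t_1]$. For these $t$ and all $X\in[x_0,M]$,
\begin{equation}\label{integrated}
\mathcal{L}_X(t)+\frac k8\int_{t_0}^t\mathcal{G}_X\,ds\le\mathcal{L}_X(t_0)+C_2\sqrt{\xi/L}\,(t-t_0).
\end{equation}
\end{cor}
\begin{proof}
If $r(x_0/2,t)\ge L$, then $\mathcal{L}_{x_0}(t)\ge\frac L3\int_{x_0/2}^{x_0}x\,dx=x_0^2L/8$. By (\ref{well}) and (\ref{lyap}), there is no first time in $[t_0,t_1]$ at which this happens. Now integrate (\ref{lyap}).
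\end{proof}

A large Jeans number places the solution in this set. Fix a constant
\begin{equation*}
J_0\ge\max\{4/c_0,\ 384(1+C_1)^2\}
\end{equation*}
that exceeds $J(0)$ for all data satisfying Assumption \ref{data}. This is possible by (\ref{C0}).

\begin{lem}\label{entry}
Suppose that $J:=J(t_0)\ge J_0$ and that the maximum defining $J$ is attained at $x_0$. Let $L=4x_0/J$ and assume $2\xi<L$. Then (\ref{parameters}) holds and $\mathcal{L}_{x_0}(t_0)\le x_0^2L/16$.
\end{lem}
\begin{proof}
The choice of $J_0$ gives $L\le c_0x_0$. At time $t_0$ we have $r\ge x/J$, so $\phi\le\min\{L,JL^2/x\}$ and $\int_0^M\phi^2dx\le2JL^3$. Also $r\le L/4$ for $x\le x_0$. Thus
\begin{equation*}
\mathcal{L}_{x_0}(t_0)\le(1+C_1)^2JL^3+\frac{x_0^2}4\Psi\Big(\frac L4\Big)=\Big(\frac{16(1+C_1)^2}J+\frac1{48}\Big)x_0^2L\le\frac{x_0^2L}{16}.\qedhere
\end{equation*}
\end{proof}

\subsection{Proof of Theorem \ref{Thm1} and Theorem \ref{Thm2}}
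\begin{lem}\label{lifespan}
If $\xi=0$ and $J(t_0)\ge J_0$, then $T_*\le t_0+\dfrac{256}{\varepsilon J(t_0)}$.
\end{lem}
\begin{proof}
Take $x_0$ and $L$ as in Lemma \ref{entry}. Since $\xi=0$, Corollary \ref{invariant} applies for every $t_1<T_*$. Suppose that $J\le2J(t_0)$ on $[t_0,t_1]$. On this interval $r(x_0/4,t)\ge L/32$, so $\psi_*^2\ge\frac16$, and (\ref{Glower}) gives $\mathcal{G}_{x_0}\ge x_0^2/64$. By (\ref{integrated}),
\begin{equation*}
t_1-t_0\le\frac{32L}k=\frac{128}{\varepsilon J(t_0)}.
\end{equation*}
So within this time either the solution ceases to exist or $J$ doubles. We repeat the argument at each doubling. If $T_*$ exceeded $t_0+256/(\varepsilon J(t_0))$, then $J$ would be unbounded on a compact subinterval of $[0,T_*)$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm1}]
If $T_*<\infty$, then (\ref{blowup}) follows from Corollary \ref{criterion} and Lemma \ref{lifespan}.

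Let $T_*=\infty$. Lemma \ref{lifespan} shows that $J<J_0$ for all time, so $\int_0^\infty\mathcal{D}\,dt<\infty$ by Lemma \ref{energy}. By Lemma \ref{compact}, every sequence $t_j\to\infty$ has a subsequence along which $r(\cdot,t_j)$ converges in $L^2(0,M)$ to an equilibrium. The curve $t\mapsto r(\cdot,t)$ is continuous in $L^2$, so its limit set is nonempty, compact and connected. By Lemma \ref{equilibria} this set is countable, and hence it is a single point. The mass functions are monotone and their limit is continuous, so they converge uniformly.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm2}]
Let $M>\MBE$. Corollary \ref{reach} with $\bar J=J_0$ and Lemma \ref{lifespan} give $T_*\le T_0+256/(\varepsilon J_0)$. Then (\ref{blowup}) holds by Theorem \ref{Thm1}. For $M\le\MBE$, Lemma \ref{equilibria} provides a smooth static solution.
\end{proof}

\subsection{Proof of Theorem \ref{Thm3}}
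Let $M>\MBE$ and $\xi>0$. The solutions are global by Corollary \ref{criterion}. We first show that the free boundary itself comes close to the center.

\begin{lem}\label{shrink}
For every sufficiently small $\ell>0$ there are $T(\ell)<\infty$ and $\xi(\ell)>0$ such that $\min_{[0,T(\ell)]}R\le\ell$ whenever $\xi\le\xi(\ell)$.
\end{lem}
\begin{proof}
\textbf{Step 1: the gas spends little time in a small annulus.}
Let $t_0$ be the first time at which $J=J_0$. For small $\xi$, Corollary \ref{reach} gives $t_0\le T_0$. Take $x_0$ and $L$ as in Lemma \ref{entry}. Lemma \ref{meandensity} gives $x_0\le C(x_0/J_0)^3$. So $x_0$, $k$ and $L$ have positive lower bounds independent of $\xi$, and we may assume $\ell\le\min\{L,1\}$.

Fix $T>T_0$. If $\xi$ is small in terms of $T$, Corollary \ref{invariant} gives $r(x_0/2,t)<L$ on $[t_0,T]$ and $\int_{t_0}^T\mathcal{G}_M\,dt\le C$, where $C$ does not depend on $T$.

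Let $\mathcal{M}(t)$ be the mass in $\{\ell/2<r<\ell\}$. We claim that $\mathcal{M}\le C(\ell)\mathcal{G}_M$. This is clear if all particles in the annulus have $x\ge x_0/4$. Otherwise $r(x_0/4,t)>\ell/2$, and (\ref{Glower}) bounds $\mathcal{G}_M$ below by a positive constant depending on $\ell$, while $\mathcal{M}\le M$. Consequently
\begin{equation}\label{annulus}
\int_{t_0}^T\mathcal{M}\,dt\le C(\ell).
\end{equation}

\textbf{Step 2: the external pressure pushes the boundary inwards.}
Suppose that $R\ge\ell$ on $[t_0,T]$, and let $t\in[t_0+\nu,T]$. By (\ref{Nformula}),
\begin{equation*}
N(t)\ge\frac\Pi2\min_{[t-\nu,t]}R^2\ge\frac{\Pi\ell^2}2.
\end{equation*}
By (\ref{upper}), $R(s)\ge R(t)/e-\nu C_1$ for $s\in[t-\nu,t]$. Hence $N\ge\Pi R^2/18$ when $R$ is large. We can therefore fix a constant $R_1>1$ such that
\begin{equation}\label{far}
\int_{\{r>R_1\}}b(r)\,dx\le\frac\nu2N,\qquad\text{where }b(r)=\frac{2\nu}r+\frac r\nu+C_1.
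\end{equation}
Indeed, the left side vanishes if $R\le R_1$ and is at most $CR$ otherwise.

Define a continuous function $h\ge0$ as follows. Let $h=1$ on $[R_1,\infty)$, let $\nu h'+bh=0$ on $[\ell,R_1]$, let $h$ be affine on $[\ell/2,\ell]$, and let $h=0$ on $[0,\ell/2]$. Then $h\ge1$ on $[\ell,\infty)$. Put
\begin{equation*}
Y(t)=\int_0^M\int_0^{r(x,t)}h(s)\,ds\,dx\ge0.
\end{equation*}
Take $\xi\le\ell/2$. We use $u=v-\nu(n_x-2/r)$ and integrate by parts. With (\ref{upper}) and (\ref{far}) this gives
\begin{equation*}
\begin{aligned}
Y'&=\int_0^M\Big(hv+\nu h'+\frac{2\nu h}r\Big)dx-\nu h(R)N\\
&\le\int_0^M(\nu h'+bh)\,dx-\nu N\le C(\ell)\mathcal{M}-\frac{\nu\Pi\ell^2}4.
\end{aligned}
\end{equation*}
By (\ref{upper}) and $t_0\le T_0$ we have $Y(t_0+\nu)\le C(\ell)$. Together with (\ref{annulus}), this forces $T\le C(\ell)$. Choose $T=T(\ell)$ larger than this constant, and then $\xi(\ell)$ small enough for Step 1.
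\end{proof}

Next we pass from one small radius to a much smaller one, with little loss of time and mass.

\begin{lem}\label{step}
There are constants $\ell_*>0$ and $C_3$ with the following property. Let $\ell\le\ell_*$, $x_0\in[M/2,M]$ and $t_0+1\le T$. Suppose that $m(\ell,t_0)\ge x_0$ and that $\xi$ is small in terms of $\ell$ and $T$. Then
\begin{align}
m(\ell^{\frac12},t)&\ge x_0-C_3\ell^{\frac14}\quad\text{for all }t\in[t_0,T],\label{stay}\\
m(\ell^{\frac32},t_1)&\ge x_0-C_3\ell^{\frac14}\quad\text{for some }t_1\in[t_0,t_0+\ell^{\frac14}].\label{fall}
\end{align}
\end{lem}
\begin{proof}
Take $L=\ell^{1/2}$. Since $\phi\le L$ and $\Psi(\ell)=\frac23L^{5/2}$, we have $\mathcal{L}_{x_0}(t_0)\le CL^2$. For small $\ell_*$ and $\xi$, conditions (\ref{parameters}) and (\ref{well}) hold on $[t_0,T]$, and the last term of (\ref{integrated}) is at most $L^2$. Therefore
\begin{equation}\label{L2}
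\sup_{[t_0,T]}\mathcal{L}_{x_0}+\int_{t_0}^T\mathcal{G}_{x_0}dt\le CL^2.
\end{equation}
Let $x_1(t)=\min\{m(L,t),x_0\}$. By Corollary \ref{invariant}, $x_1\ge x_0/2\ge M/4$. The particles in $(x_1,x_0]$ have $\Psi=2L/3$, so
\begin{equation*}
\frac L6(x_0^2-x_1^2)\le\mathcal{L}_{x_0}\le CL^2.
\end{equation*}
Thus $x_0-x_1\le CL$, which gives (\ref{stay}).

By (\ref{L2}), there is $t_1\in[t_0,t_0+L^{1/2}]$ with $\mathcal{G}_{x_0}(t_1)\le CL^{3/2}$. Let $x_2=\min\{m(L^3,t_1),x_0\}$. At time $t_1$ the particles in $(x_2,x_1)$ have $L^3\le r<L$, and hence $\psi^2\ge L$. So $\frac L2(x_1^2-x_2^2)\le CL^{3/2}$ and $x_1-x_2\le CL^{1/2}$. This gives (\ref{fall}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm3}]
We may assume $\kappa\le M/2$. Define $\ell_{i+1}=\ell_i^{3/2}$, where $\ell_0\le\ell_*$ is so small that Lemma \ref{shrink} applies and
\begin{equation*}
\sum_{i\ge0}\ell_i^{\frac14}\le\min\{1,\kappa/C_3\}.
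\end{equation*}
Put $T_\kappa=T(\ell_0)+1$. Given $s>0$ and $t\ge T_\kappa$, choose $q$ with $\ell_q^{1/2}\le s$, and let $T=t+1$.

For small $\xi$, Lemma \ref{shrink} gives a time $t_0\le T(\ell_0)$ with $m(\ell_0,t_0)=M$. Applying (\ref{fall}) $q$ times, we find $t_q\le T_\kappa$ with
\begin{equation*}
m(\ell_q,t_q)\ge M-C_3\sum_{i<q}\ell_i^{\frac14}.
\end{equation*}
Then (\ref{stay}) gives $m(s,t)\ge M-\kappa$. Only finitely many smallness conditions were imposed on $\xi$, so they hold for $\xi_j$ when $j$ is large. This proves (\ref{atom}).
\end{proof}

\section*{Appendix}
\appendix
\section{Local existence and continuation}\label{applocal}
We use the linear theory of \cite[Chapter IV]{LSU} for a scalar uniformly parabolic equation on a smooth bounded domain, with a Neumann or a zero Dirichlet condition on each boundary component and with compatible data.
\begin{enumerate}
\item[(a)] Suppose the coefficients and the source are in $C^{\beta,\beta/2}$, the initial value is in $C^{2+\beta}$, and the Neumann datum is in $C^{1+\beta,(1+\beta)/2}$. Then there is a unique solution in $C^{2+\beta,1+\beta/2}$, bounded in terms of these norms.
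\item[(b)] Suppose the leading coefficients are H\"older continuous and the other coefficients and the source are bounded. For initial and boundary data as in (a), the solution is then bounded in $W^{2,1}_p$ for every $p<\infty$, and hence in $C^{1+\beta,(1+\beta)/2}$.
\end{enumerate}

\begin{lem}\label{local}
Compatible spherically symmetric data with $0<\rho_0\in C^{1+\beta}$ and $\bu_0\in C^{2+\beta}$ launch a unique classical solution. Its time of existence is bounded below in terms of these norms, $\min\rho_0$, $\xi$, and upper and lower bounds for $R(0)-\xi$.
\end{lem}
\begin{proof}
For radial fields $D\bu=\nabla\bu$. Let $\bU=\bu\circ\eta$, $\eta=\by+\int_0^t\bU\,dt'$, $A=(\nabla\eta)^{-1}$ and $s=|\by|$. Then $\rho\circ\eta=\rho_0\det A$, and (\ref{nsp})-(\ref{bc}) become
\begin{equation}\label{fixed}
\begin{gathered}
\rho_0\pt U_i=\nu\,\dv(\rho_0AA^T\nabla U_i)-\sum_l\partial_l(\rho_0A_{li})-\rho_0\,m(s,0)\frac{\eta_i}{|\eta|^3},\\
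\nu\,\partial_s\bU=|\partial_s\eta|\Big(1-\frac{P\det\nabla\eta}{\rho_0}\Big)\frac\by s\quad\text{at }s=R(0),
\end{gathered}
\end{equation}
with $\bU=0$ on the core if $\xi>0$. The gravitational term is H\"older continuous at the center, because $m(s,0)/s^3$ and $|\eta|/s$ are averages of $\frac{4\pi}3\rho_0$ and of $|\partial_s\eta|$.

Take a radial field $\bU$ with initial value $\bu_0$ in a large ball of $C^{2+\beta,1+\beta/2}(\overline{\Omega_0}\times[0,T])$. Compute $\eta$ from it, and solve the resulting linear problem (\ref{fixed}) componentwise by (a). The solution is radial by uniqueness. Since $\eta$ is a time integral of $\bU$, the coefficients, the source and the Neumann datum depend on $\bU$, in the norms of (a), with Lipschitz constant $O(T^{(1-\beta)/2})$. They differ from their values at $t=0$ by the same order. For small $T$ the solution map is therefore a contraction of the ball.
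\end{proof}

\begin{lem}\label{continuation}
Let a classical solution with data as in Assumption \ref{data} be defined on $[0,T)$, $T<\infty$. If $m/r^3$ is bounded on $[0,T)$, then the solution extends beyond $T$.
\end{lem}
\begin{proof}
In this proof constants may depend on $T$, on $\xi$, on the data and on the bound for $m/r^3$. By (\ref{upper}), (\ref{vformula}) and (\ref{Nformula}), $v$ and $m/r^2$ are bounded, and $R$ and $N$ are bounded above and away from zero. In Eulerian variables,
\begin{equation}\label{ueq}
\begin{gathered}
\pt u+(2u-v)\pr u=\nu\Big(\pr^2u+\frac2r\pr u-\frac{2u}{r^2}\Big)+\frac{u-v}\nu-\frac m{r^2},\\
\nu\,\pr u|_{r=R}=1-\frac{\Pi R^2}N.
\end{gathered}
\end{equation}
Choose $B>\sup|\pr u(R,t)|$ and let $z=\pm u-Br$. A positive spatial maximum of $z$ is attained at an interior point. There $\pm\pr u=B$, $\pm\pr^2u\le0$ and $\pm u>Br$, so (\ref{ueq}) gives $\pt z\le C(1+z)$. Hence $u$ is bounded, and so is $\delta=(v-u)/\nu$. Since $\rho|_{r=R}=N/(4\pi R^2)$, we obtain $C^{-1}\le\rho\le C$. In particular $R-\xi\ge C^{-1}$.

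With $\bv=v\bx/r$, (\ref{ueq}) is the system
\begin{equation*}
\pt\bu+(2\bu-\bv)\cdot\nabla\bu=\nu\Delta\bu+\frac{\bu-\bv}\nu-\nabla\varPhi.
\end{equation*}
The radius $R$ and the Neumann datum are Lipschitz in time. Map $\Omega_t$ onto $\Omega_0$ by a radial map that is affine in $r$. By (b), $\bu$ is bounded in $C^{1+\beta,(1+\beta)/2}$. Thus the flow is uniformly bi-Lipschitz and $R'$ is H\"older continuous. The field $\nabla\varPhi=m\bx/r^3$ is Lipschitz in space and time, because $\rho$ and $u$ are bounded. By the vector form of (\ref{vformula}), so is $\bv$.

Now (a) bounds $\bu$ in $C^{2+\beta,1+\beta/2}$, and $\nu\nabla\log\rho=\bv-\bu$ bounds $\rho(\cdot,t)$ in $C^{1+\beta}$. These bounds are uniform for $t<T$. Lemma \ref{local}, applied at a time close to $T$, extends the solution.
\end{proof}

\end{document}
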